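\documentclass[a4paper, 12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{thmtools, thm-restate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\rk}{rk}
\setlist[enumerate]{label=(\alph*)}

\begin{document}

\title{On the exceptional fibers of Seifert fibered L-space surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Seifert fibered L-space over $S^2$ which arises by Dehn surgery on a knot in $S^3$ has at most four exceptional fibers. This bound is sharp. The proof uses a unit vector in the lattice obtained by gluing the surgery trace to a plumbing. When this lattice is indefinite, the vector comes from a pseudoholomorphic curve.
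\end{abstract}

\maketitle

\section{Introduction}
A basic problem in Dehn surgery is to decide which Seifert fibered spaces arise from knots in $S^3$. Torus knots and many hyperbolic knots give spaces with three exceptional fibers, and some satellite knots give spaces with four \cite{MM}. No example with five is known, and it is expected that none exists. We confirm this for L-spaces fibered over $S^2$.

\begin{restatable}{thm}{mainthm}\label{thm:main}
Let $Y$ be a Seifert fibered space over $S^2$ which is an L-space. If $Y$ is obtained by Dehn surgery on a knot in $S^3$, then $Y$ has at most four exceptional fibers.
\end{restatable}

The bound is attained. There is an unknot linking the trefoil five times whose exterior in the $6$-surgery is Seifert fibered over the disk, with multiplicities $2,3$ and with the meridian as a fiber \cite{DMM,Mot}. Replace a neighborhood of this unknot by a trefoil exterior so that the fibers match. This gives a satellite knot whose $156$-surgery has multiplicities $2,2,3,3$. Its Euler invariant has absolute value $156/36>4$, so it is an L-space. We make no claim about surgeries which are not L-spaces, or about non-orientable base surfaces.

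Boyer--Zhang \cite{BZ94,BZ98} showed that a Seifert fibered surgery with at least four exceptional fibers must be integral. Miyazaki--Motegi \cite{MM} analyzed the case of satellite knots, and such surgeries have been excluded for special classes of knots, for example for Montesinos knots by Ichihara--Jong \cite{IJ}. We know of no bound in the literature which applies to all hyperbolic L-space knots.

The closest precedent for our method is Greene's changemaker obstruction \cite{Gr13,Gr15}. It applies when the surgery trace and a plumbing glue to a definite manifold, which happens for only one of the two orientations of $Y$. With the other orientation, $Y$ often has no definite filling of the required sign \cite{LL}. In that case we glue a symplectic cap to a Stein filling, as Lisca did for lens spaces \cite{Lis}. The cap is Gay's \cite{Gay}, and the filling is supplied by a recent theorem of Cavallo--Matkovi\v{c} \cite{CM}. For either orientation we obtain a unit vector $u$ pairing once with the class of the knot. The rest of the proof uses the fact that the $d$-invariants of a surgery vary slowly. We show that if the plumbing has at least five legs, then $u$ can neither pair non-trivially with three legs nor be orthogonal to three legs.

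Section~\ref{sec:prelim} fixes notation and describes the $d$-invariants. In Section~\ref{sec:unit} we construct $u$. In Section~\ref{sec:legs} we show that $u$ meets at most two legs. In Section~\ref{sec:orth} we study the remaining legs, and in Section~\ref{sec:proof} we prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}
Up to orientation, a Seifert fibered rational homology sphere over $S^2$ has the form $Y=S^2(e;\frac{p_1}{q_1},\dots,\frac{p_k}{q_k})$, where $0<q_i<p_i$ and $\eps=e-\sum q_i/p_i>0$. It bounds a positive definite star-shaped plumbing. The central vertex $x_0$ has weight $e$, and the weights on the $i$th leg are the entries of the negative continued fraction of $p_i/q_i$. Let $\Lambda$ be the intersection lattice, with adjacent vertices pairing to $-1$. Put
\[b_i=p_i-q_i,\qquad r_i=b_i/p_i,\qquad\text{so that}\quad \eps=e-k+\textstyle\sum r_i.\]
Order the legs so that $r_1\ge\dots\ge r_k$. We call the first three legs \emph{core} legs and the others \emph{spare} legs.

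The space $Y$ is an L-space if and only if the plumbing is rational \cite{Nem}. By \cite{Pin} this means that
\begin{equation}\label{eq:rational}
(e-k)t+\textstyle\sum_i\fl{tr_i}\ge-1\quad\text{for all } t\ge0.
\end{equation}
From now on we assume that $Y$ is an L-space and that $k\ge5$. Then $e\ge k-1$. When $e=k-1$, the L-space condition says that there are no coprime $0<a<m$ with $r_1<\frac am$, $r_2<\frac{m-a}m$ and $r_3<\frac1m$ \cite{LS}. Hence the space with $e=2$ and only the core legs is also an L-space. Its Euler invariant is positive, since otherwise its reverse would have central weight $1$ and violate \eqref{eq:rational}. Thus, for $e=k-1$,
\begin{equation}\label{eq:core}
r_1+r_2+r_3>1\quad\text{and}\quad\fl{tr_1}+\fl{tr_2}+\fl{tr_3}\ge t-1\quad\text{for all }t\ge0.
\end{equation}
For every $e$ it follows that $\eps>r_i$ for each spare leg $i$.

\subsection*{States}
We use the group $\LL=\langle \bc,\bx_1,\dots,\bx_k\mid p_i\bx_i=\bc\rangle$ of \cite{GL}, written additively, and call its elements \emph{states}. A state can be written uniquely as $L=\fl L\bc+\sum l_i\bx_i$ with \emph{residues} $0\le l_i<p_i$. We write $L\ge0$ if $\fl L\ge0$, and we put
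\[\deg L=\fl L+\textstyle\sum l_i/p_i,\qquad \chi(L)=\fl L+1,\]
\[N=(e-k)\bc+\textstyle\sum b_i\bx_i,\qquad \omega=(k-2)\bc-\sum\bx_i.\]
Then $\deg N=\eps$ and $\chi(\omega-L)=-\chi(L)$.

Let $g=\eps x_0^*$ be the rational vector which is orthogonal to the legs and has coefficient $g(x_0)=1$. Along the $i$th leg its coefficients decrease from $q_i/p_i$ to $1/p_i$. For $\zeta\in\Lambda^*$ put
\[[\zeta]=(\zeta\cdot x_0)\bc+\sum_i\sum_{x\in\text{leg }i}(\zeta\cdot x)\,p_i\,g(x)\,\bx_i .\]
This identifies $\LL$ with the quotient of $\Lambda^*$ by the span of the legs, and $[x_0]=N$. Define $\xi_0$ by $\xi_0\cdot x=x^2-2$ for all vertices $x$, so that $[\xi_0]=\omega+N$. The state of a characteristic covector $\xi$ is $[(\xi_0-\xi)/2]$. Let $G(L)$ be the minimum of $\xi^2/8$ over all $\xi$ with state $L$. The next lemma is a form of N\'emethi's calculation in \cite{Nem}.

\begin{lemma}\label{lem:G}
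We have $G(L+N)-G(L)=\chi(L)$ and $G(\omega+N-L)=G(L)$. Moreover,
\[G(L)=\frac{(\deg L-\frac12\deg(\omega+N))^2}{2\eps}+\sum_iG_i(l_i),\]
where $G_i$ is a function on $\Z/p_i$ with $G_i(l+b_i)-G_i(l)=\frac12(1-\frac1{p_i})-\frac l{p_i}$ for $0\le l<p_i$.
\end{lemma}
\begin{proof}
Consider one leg, with fraction $p/q$ and first weight $a$, and put $\mu=\sum(\zeta\cdot x)g(x)$, summed over the leg. Let $\Phi(j)$ be the minimum of $\frac12(z^2-\xi_0\cdot z)+\zeta\cdot z-jz_1$ over vectors $z$ in the leg, where $z_1$ is the first coefficient. We claim that $\Phi(j+1)-\Phi(j)=\fl{\mu-jq/p}$. By induction on the length, the minimum with $z_1=y$ fixed increases by $1+\fl{(y+\mu)p/q}-j$ when $y$ increases by one. These increments are non-decreasing integers, so $\Phi(j)-\Phi(j+1)$ is the largest minimizing $y$, which is $\ce{jq/p-\mu}$. This proves the claim, and summing over the legs gives the first identity.

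The second identity comes from $\xi\mapsto-\xi$. The displayed formula comes from decomposing $\xi$ orthogonally along $g$ and the legs. The increments of $G_i$ are then determined by the first identity, since they have mean zero.
\end{proof}

By \eqref{eq:rational} we have
\begin{equation}\label{eq:unimodal}
\chi(L+tN)\ge\chi(L)-1\quad\text{for all }t\ge0.
\end{equation}
So the sequence $G(L+tN)$ never decreases after it has increased. We call $L$ \emph{minimal} if this sequence attains its minimum over $t\in\Z$ at $t=0$. A \emph{dip} of $L$ is an integer $t\ge1$ with $\chi(L+tN)<0$. We say that leg $i$ \emph{ticks} at time $t$ if the $i$th residue of $L+tN$ is less than $b_i$. Then $\chi(L+tN)-\chi(L+(t-1)N)$ equals $e-k$ plus the number of legs ticking at time $t$.

\begin{lemma}\label{lem:safe}
Suppose that $e=k-1$. Let $L=-\bc+\sum l_i\bx_i$, where $0\le l_i<p_i$ on core legs and $0\le l_i<p_i+b_i$ on spare legs.
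\begin{enumerate}
\item If $l_i\ge p_i-b_i$ on some spare leg, or $l_i\ge b_i$ on all core legs, then $L$ has no dip.
\item If $l_i<b_i$ on some spare leg, or $l_i=0$ on two core legs, then $L$ is minimal unless it has a dip.
\end{enumerate}
For arbitrary $e$, a state $L$ is minimal in each of the following cases:
\begin{enumerate}[start=3]
\item $\chi(L)=1$ and three residues of $L$ vanish;
\item $0\le L\le\omega+N$;
\item $\chi(L)=0$ and $e\ge k$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) and (b) we have $\chi(L+tN)=-t+\sum\fl{(l_i+tb_i)/p_i}$, so (a) follows from \eqref{eq:core}. At a time $-t<0$, a core leg contributes at most $-\fl{tr_i}$, and it contributes $-\ce{tr_i}$ if $l_i=0$. A spare leg contributes at most $0$, and at most $-1$ if $l_i<b_i$. By \eqref{eq:core}, the three numbers $tr_1,tr_2,tr_3$ sum to at least $t-1$ when all are rounded down, to at least $t$ when two are rounded up, and to at least $t+1$ when all are rounded up. This gives $\chi(L-tN)\le0$ in (b), and also in (c) when $e=k-1$. In (c) there is no dip by \eqref{eq:unimodal}. If $e\ge k$, then $\chi(L+tN)$ is non-decreasing in $t$, and (c) and (e) follow. Part (d) follows from \eqref{eq:unimodal} applied to $L$ and to $\omega+N-L$.
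\end{proof}

\subsection*{The surgery}
Suppose now that $S^3_n(K)=\eta Y$, where $n$ is a positive integer and $\eta=\pm1$. Then $K$ is a non-trivial fibered knot of genus $g_K=\tau(K)$, and $n\ge2g_K-1$ \cite{OS05,Ni,OS11}. Label a $\mathrm{spin}^c$ structure on the trace by the value $t\equiv n\bmod 2$ of its Chern class on a generator $\sigma$ of $H_2$. Define $V(t)$ by
\[d(S^3_n(K),t)=\tfrac14\left(t^2/n-1\right)-2V(t).\]
By \cite{NW,OS11}, $V$ is an even function with non-negative integer values. It is non-decreasing in $|t|$, it increases by at most one at each step in $[0,n]$, and it vanishes exactly when $|t|\le n-2g_K$. It follows that
\begin{equation}\label{eq:lip}
|d(S^3_n(K),t+2)-d(S^3_n(K),t)|\le2-1/n\quad\text{for all }t.
\end{equation}

Glue the trace to the plumbing to form a closed simply connected manifold $X$. Let $Z$ be its intersection lattice, with the sign chosen so that $\Lambda\subset Z$ is positive definite. Then $\Lambda=\sigma^\perp$ and $\sigma^2=-\eta n$. For characteristic $c\in Z$ put $h(c)=(c^2-\operatorname{sign}Z)/8$. The $d$-invariants of $Y$ are the numbers $2G(L)-\frac14\rk\Lambda$ for $L$ minimal \cite{OS03}. Therefore
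\begin{equation}\label{eq:column}
\min\{h(c):c\cdot\sigma=t\}=-\eta V(t).
\end{equation}

\section{The unit vector}\label{sec:unit}
\begin{prop}\label{prop:unit}
There is a vector $u\in Z$ with $u\cdot\sigma=1$ and $u^2\le1$.
\end{prop}
\begin{proof}
For $\eta=-1$ this is part of Greene's argument \cite{Gr15}. The lattice $Z$ is diagonal by Donaldson's theorem \cite{Don}, and $h(c)=0$ exactly when all coordinates of $c$ are $\pm1$. By \eqref{eq:column} the values of $c\cdot\sigma$ on these vectors form a progression with difference two. So some coordinate of $\sigma$ is $\pm1$.

Now let $\eta=1$. The open book of $K$ supports the standard contact structure \cite{Hed}. Attaching a $2$-handle along the binding with framing greater than the page framing turns a convex boundary into a concave one \cite{Gay}; see also \cite[Section 2]{EMPR}. Thus the trace is a symplectic cap for a contact structure $\zeta$ on $-Y$, and $\zeta$ is supported by the rational open book whose binding is the dual knot.

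\begin{claim}
The contact invariant $c^+(\zeta)$ is non-zero.
\end{claim}
\begin{proof}
By \cite{HP}, the class $\widehat c(\zeta)$ is the image in $\widehat{HF}(Y)$ of the generator of the bottom filtration level of the dual knot. We compute this filtration with the mapping cone of \cite[Theorem 1.1]{HL}, truncated so that the first summand is $\widehat A_{1-g_K}$. Write $C=CFK^\infty(K)$. The bottom level is the subcomplex $C\{i=0,\,j\le-g_K\}$ of $\widehat A_{1-g_K}$. The quotient is $C\{i\le0,\,j=1-g_K\}\simeq C\{i=0,\,j\le g_K-1\}$, which is acyclic because $K$ is fibered and $\tau(K)=g_K$. So the generator survives in the quotient complex $\widehat A_{1-g_K}$ of the cone, and $\widehat c(\zeta)\neq0$. As $Y$ is an L-space, $c^+(\zeta)\ne0$.
\end{proof}

By \cite[Theorem 1.1]{CM}, a contact structure with $c^+\ne0$ on the boundary of a negative definite star-shaped plumbing is induced by a Stein structure on the complete blow-down of that plumbing. Our plumbing has no vertex of weight one. Hence $X$, oriented as the trace, has a symplectic form which is exact on the plumbing. We have $b^+(X)=1$, and we may choose the sign of $\sigma$ so that the symplectic class is a positive multiple of its dual.

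For the rest of this proof, products refer to the intersection form of $X$, which is $-Z$. The adjunction inequality for $b^+=1$ \cite{LiLiu1} gives $c_1\cdot\sigma\ge n+2-2g_K>0$. The Seiberg--Witten moduli space of a characteristic vector $c$ has expected dimension $-2(1+h(c))$, so $h(c_1)=-1$. By \eqref{eq:column} and the monotonicity of $V$, there is a characteristic vector $c_1+2a$ with $h(c_1+2a)\le-1$ and $a\cdot\sigma=1$. Thus $a^2+c_1\cdot a\ge0$.

By wall crossing \cite{LiLiu2} and Taubes' theorem \cite{Tau}, one of $a$ and $-c_1-a$ is represented by a pseudoholomorphic curve. The second class has negative area, so it must be $a$. Since $a$ has the least positive area of any integral class, the curve is irreducible and simple. The adjunction formula gives $a^2-c_1\cdot a\ge-2$. Hence $a^2\ge-1$, and we take $u=-a$.
\end{proof}

Let $v=u+\eta\sigma/n$ be the projection of $u$ to $\Lambda^*$. Then $v^2=u^2+\eta/n$. We have $Z=\Lambda\oplus\Z u$ as groups, so $v$ generates $\Lambda^*/\Lambda$. Let $\phi=v\cdot x_0^*$ be the central coefficient of $v$. If $\phi=0$, then $x_0^*\in\Lambda$. This is impossible, because $x_0^*$ has the coefficient $1/(\eps p_k)\in(0,1)$. After negating $u$ and $\sigma$ if necessary, we assume that $\phi>0$.

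Let $I$ be the set of legs containing a vertex which pairs non-trivially with $v$, and let $U$ be the set of the other legs. Put $M=[v]$, with residues $m_i$, so that $\deg M=\eps\phi$. Define
\[A(L)=G(L+M)-G(L).\]
Lemma~\ref{lem:G} gives
\begin{equation}\label{eq:A}
A(L+N)-A(L)=\chi(L+M)-\chi(L),\qquad A(\omega+N-M-L)=-A(L).
\end{equation}
It also gives $A(L)=\phi\deg L+\sum_{i\in I}a_i(l_i)+\text{const}$, where $a_i(l)=G_i(l+m_i)-G_i(l)$ satisfies
\begin{equation}\label{eq:a}
a_i(l+b_i)-a_i(l)=\begin{cases}1-m_i/p_i&\text{if }p_i-m_i\le l<p_i,\\-m_i/p_i&\text{if }0\le l<p_i-m_i.\end{cases}
\end{equation}
In particular $A(L+E)=A(L)+\phi\deg E$ whenever the $I$-residues of $E$ vanish. Finally, \eqref{eq:lip} implies that
\begin{equation}\label{eq:key}
A(L)\ge-1+\tfrac1{2n}\ \text{ if $L$ is minimal},\qquad A(L)<1\ \text{ if $L+M$ is minimal}.
\end{equation}

\section{The legs which meet the unit vector}\label{sec:legs}
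Add a vertex $*$ to the plumbing graph, and join each leg vertex to $*$ by enough edges to make its degree equal to its weight. We regard each leg as a network from $x_0$ to $*$, and a vector $z$ as a function on the vertices with $z(*)=0$. Then
\[z^2=\sum_{\text{edges}}(\nabla z)^2+(e-k)z(x_0)^2.\]
We call the drop of $z$ along an edge its \emph{current}. For a leg vertex $x$, the pairing $z\cdot x$ is the total current out of $x$. The vector $g$ sends a current $r_i$ through leg $i$, and its drops over all edges of that leg sum to $1+r_i-1/p_i$. The first $\fl{1/r_i}$ edges of the leg are in series. We call the $\fl{1/r_i}-1$ vertices between them the \emph{string}; they have weight two.

For the first vertex of a leg, part (a) of the following lemma is the estimate behind the embedding inequality of Issa--McCoy \cite[Theorem 6]{IM}.

\begin{lemma}\label{lem:norm}
Let $y$ lie in the dual lattice of a single leg with $r=1-q/p$, and put $\mu=\sum(y\cdot x)g(x)$.
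\begin{enumerate}
\item If $y$ pairs non-trivially with the first vertex or with a vertex of the string, then $y^2\ge1-r$.
\item We have $y^2\ge|\mu|$, with strict inequality if $0<y^2<1-r$.
\item If $|\mu|\ge r$, then $y^2\ge1-r$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (a) and (b) by induction on the length. Put $\theta=1-r$, let $\nu$ be the pairing of $y$ with the first vertex, and use primes for the leg with that vertex deleted. Then $\mu=\theta(\nu+\mu')$ and $y^2=y'^2+\mu^2/\theta$.

Suppose that $\nu\ne0$. We may assume that the length is at least two. If the first weight is two, then after reflecting in the first vertex if necessary, $y$ also pairs non-trivially with the second vertex. We are done if $|\mu'|\ge1$. Otherwise $y^2\ge|\mu'|+\theta(1-|\mu'|)^2$, which is at least $\theta$ when $|\mu'|\ge2-1/\theta$. The remaining case has first weight two and $|\mu'|<\theta'$, and then $y^2\ge\theta'+\theta(1-\theta')^2=\theta$. Reflections in the string give the rest of (a).

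If $y^2\ge\theta$, then $\mu^2\le\theta y^2\le(y^2)^2$. If $y^2<\theta$, then $\nu=0$ and $y^2\ge|\mu'|=|\mu|/\theta$. This proves (b).

For (c) we may assume that $y$ is orthogonal to the string. With $a=\fl{1/r}$, the first $a$ edges carry current $\pm\mu$, and the $a$th vertex has an edge to $*$ carrying $\pm a\mu$. Hence $y^2\ge a(a+1)r^2>\frac a{a+1}>1-r$.
\end{proof}

As in \cite{GrM}, we obtain characteristic covectors from orientations. An orientation of all the edges defines $\xi$ by
\[\xi\cdot z=\sum_{\text{edges}}\big(z(\text{tail})-z(\text{head})\big)+(e-k)z(x_0).\]
If $z(x_0)=0$, then $z^2\ge\xi\cdot z$. So $\xi$ has least norm among the covectors with its state. That state is $L=-\bc+\sum l_i\bx_i$, where $l_i/p_i$ is the sum of the drops of $g$ over the edges of leg $i$ which are oriented against the current of $g$. In particular $0\le l_i<p_i+b_i$. Within leg $i$, a path from $x_0$ to $*$ has total drop $1$ and a cut carries current $r_i$. Hence:
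\begin{itemize}
\item $l_i<b_i$ if and only if the leg contains a directed path from $x_0$ to $*$;
\item $l_i<p_i$ if the leg contains no directed path from $*$ to $x_0$.
\end{itemize}
The covector $\xi-2v$ has state $L+M$, so $2A(L)\le v^2-\xi\cdot v$. If the $I$-residues of $E$ vanish and $L+E$ is minimal, then \eqref{eq:key} gives
\begin{equation}\label{eq:three}
\xi\cdot v\le3+2\phi\deg E.
\end{equation}

Call the contribution of a leg to $\xi\cdot v$ its \emph{value}. Orienting leg $i$ \emph{downhill} for $v$, with ties broken arbitrarily, gives $l_i<p_i$ and the value $H_i=\sum|\nabla v|$. If $i\in I$, then $H_i\ge1$. If $i\in U$, then $v=\phi g$ on the leg, so $l_i=0$ and $H_i=\phi(1+r_i-1/p_i)\ge\phi$. We need three other ways of orienting a leg.

\emph{Type 1.} Orient a path from $x_0$ to $*$ forwards, and the other edges downhill. Then $l_i<b_i$, and the value is at least $\phi$.

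\emph{Type 2.} Orient such a path backwards, except for one edge on which the forward drop of $v$ is largest. Orient the other edges downhill. Then $l_i\ge p_i-b_i$. Denote the value by $H_i'$. The number $\frac12(H_i+H_i')$ is the sum of the largest drop on the path, the total ascent along the path, and the absolute currents off the path. It is positive, and it is at least $|v\cdot x|$ for each vertex $x$ of the leg. So $H_i+H_i'\ge2$ if $i\in I$.

\emph{Type 3.} If $i\in I$, choose $x$ with $v\cdot x\neq0$, and orient its edges all outwards or all inwards so that they contribute $|v\cdot x|$. Orient the remaining edges at the first vertex all outwards or all inwards so that their contribution is non-negative. Orient the rest downhill. There is no directed path between $x_0$ and $*$ in either direction, so $b_i\le l_i<p_i$. The value is non-negative, and it is at least $1$ if $i\in I$.

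\begin{prop}\label{prop:two}
We have $|I|\le2$.
\end{prop}
\begin{proof}
Suppose that $|I|\ge3$. We contradict \eqref{eq:three} with $E=0$. Legs are oriented downhill unless we say otherwise. If $e\ge k$, the downhill orientation has a minimal state and $\xi\cdot v>3$. So let $e=k-1$.

Suppose first that there is a spare leg $\lambda$ with $|I\setminus\{\lambda\}|\ge3$, and give it type 1. Complete this in two ways: give all core legs type 3, or give one other spare leg type 2. Both states are minimal by Lemma~\ref{lem:safe}. Add the two numbers $\xi\cdot v$. The leg $\lambda$ compensates for the central terms $-\phi$. Every other leg contributes a positive amount, and at least $2$ if it lies in $I$. There are at least four such legs, so the sum exceeds $6$.

Otherwise $|I|=3$, all spare legs lie in $I$, and two core legs lie in $U$. Choose two spare legs, and give first one and then the other type 2. Both states are minimal, and the sum of the two numbers $\xi\cdot v$ is at least $6+2\phi$.
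\end{proof}

\section{The legs orthogonal to the unit vector}\label{sec:orth}
We now know that $|U|\ge3$. Since $\deg M>0$, we also have $\fl M\ge-1$, with equality only if $|I|=2$. Put
\[P=\prod_Up_i,\quad Q=\prod_Ip_i,\quad\rho=\sum_Ur_i,\quad s=\sum_U\frac1{p_i},\quad w=Q\deg M\in\Z_{>0}.\]
Then $n=\eps PQ$. The set $U$ contains a spare leg or all core legs, and in either case $\eps>1/P$. So $n>Q$.

Let $Z_U$ be the span of the legs in $U$, and let $Z_I$ be the span of $u$ and the legs in $I$. These lattices are orthogonal, and their sum is primitive of corank one in $Z$. Let $v_i$ be the projection of $v$ to the span of leg $i$. The determinant of $Z_I$ is
\[\alpha=Q\Big(u^2-\sum_Iv_i^2\Big)=Q(\eps\phi^2-\eta/n)>-1.\]
If $\alpha=0$, then the quotient of $Z_I\oplus Z_U$ by its radical is unimodular and has $Z_U$ as a summand, which is absurd. So $\alpha\ge1$, the lattice $Z_I$ is positive definite, $u^2=1$, and
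\begin{equation}\label{eq:bessel}
\sum_Iv_i^2=1-\frac\alpha Q<1,\qquad \alpha n=w^2P-\eta Q,\qquad\phi=\frac{wP}n.
\end{equation}
The discriminant group of $Z_I\oplus Z_U$ is cyclic. Hence $\alpha$ and the $p_i$ with $i\in U$ are pairwise coprime. Let $\pi$ be the projection of $x_0$ to the span of $Z_I$; its $u$-coefficient is $w/\alpha$. The component $y_0$ of $x_0$ orthogonal to $Z_I\oplus Z_U$ has norm $-\eta/(\alpha P)$. This norm also equals $e-\pi^2-|U|+\rho$, so
\begin{equation}\label{eq:rho}
\rho=\frac\beta\alpha-\frac\eta{\alpha P}\quad\text{for some integer $\beta$ coprime to $\alpha$}.
\end{equation}

Write $M=j\bc+\sum_Ip_i\bar\mu_i\bx_i$ with $r_i-1<\bar\mu_i\le r_i$. Then $\fl{N-M}=e-k-j$. Let $\mu_i$ be the number attached to $v_i$ in Lemma~\ref{lem:norm}. It satisfies $\mu_i\equiv\bar\mu_i\bmod1$ and $|\mu_i|<1$.

\begin{lemma}\label{lem:phi}
If $\phi>1$, then $1/\phi=1-Q/P$. Moreover, either $I=\emptyset$ and $M=\bc$, or $I$ consists of one core leg $i$ and $M=\bx_i$.
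\end{lemma}
\begin{proof}
Let $j'$ be the number of $i\in I$ with $\bar\mu_i=r_i$. The state $L=\omega+N-M-2\bc$ has $\fl L=e-4-j-j'$. If $j+j'\le0$, then $0$ and $L$ are minimal by Lemma~\ref{lem:safe}(d). As $A(0)+A(L)=-2\phi$, this contradicts \eqref{eq:key}. So $j+j'\ge1$.

The identity $v^2=\sum v_i^2+\phi\deg M$ can be written as
\[\eta/n=(\phi-1)\deg M+j-1+\sum_I(v_i^2+\bar\mu_i).\]
If $\bar\mu_i=r_i$, then $v_i^2+\bar\mu_i\ge1$ by Lemma~\ref{lem:norm}. The other terms of the sum are positive. Indeed, if $v_i^2\le-\bar\mu_i<1-r_i$, then the same lemma gives $|\mu_i|<\min(-\bar\mu_i,r_i)$, which is incompatible with $\mu_i\equiv\bar\mu_i$. Each term is a multiple of $1/Q$, and $1/Q>1/n$. It follows that $\eta=1$, $j'=|I|$, $j=1-|I|$ and $v_i^2=1-r_i$. Thus $\deg M=\alpha/Q$, that is, $w=\alpha$.

Now $0>\eps-\deg M=e-k+\rho-1+|I|$, so $|I|\le1$. If $I=\emptyset$, then $M=\bc$. If $I=\{i\}$, then $\alpha=b_i$ divides $p_i$ by \eqref{eq:bessel}, so $M=\bx_i$; the leg is core because $\eps<r_i$. In both cases $w=\alpha=1$, and \eqref{eq:bessel} gives the value of $\phi$.
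\end{proof}

\begin{lemma}\label{lem:J}
For $i\in I$ put $J_i=r_i\phi-\bar\mu_i$. Then $H_i\ge1+J_i$. If $r_i\le\frac14$ and $J_i>0$, then $H_i\ge1+\min(1,2J_i)$. The same holds with $v$ replaced by $-v$.
\end{lemma}
\begin{proof}
We drop the index, and we do not use the sign of $\phi$. The current on the first edge is $C=r\phi-\mu$. So $J=C+\delta$, where $\delta=\mu-\bar\mu\le1$ is an integer. Call a leg vertex $x$ a source if $v\cdot x>0$ and a sink if $v\cdot x<0$.

If $\delta\le-1$, then $H\ge C\ge1+J$. Let $\delta=0$; we may assume that $C>0$. If some vertex other than the first is a source or sink, then its edges and the first edge give $H\ge1+C$. Otherwise the first vertex is a source, since $\mu>r-1$, and its other edges carry at least $1+C$.

Let $\delta=1$, so that $\mu>r$. If the sources have total strength at least two, then the edges leaving the set of sources, together with the first edge, give $H\ge\max(2,2+C)$. Otherwise there is a single source $x$, of strength one, with $g(x)\ge\mu>r$. So $x$ lies in the string. The next vertex $x'$ has $g(x')=g(x)-r$, and therefore there is no sink at or before $x'$. The edges at $x$ and $x'$ give $H\ge|C|+2|C+1|\ge2+C$.

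Finally suppose that $r\le\frac14$ and $J>0$. The first four edges carry currents congruent to $J$ modulo $1$. Each estimate above either gave $H\ge2$ or left one of these edges unused. That edge adds at least the distance from $J$ to $\Z$.
\end{proof}

\begin{lemma}\label{lem:floors}
\begin{enumerate}
\item For all $t\ge0$ we have $\fl{tN+M}\ge-1$.
\item If $|I|=2$, then $\fl{N-M}\ge-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ be the downhill orientation, with state $L$. The state $L+\bc$ is minimal by Lemma~\ref{lem:safe}(c), so $\xi\cdot v\le3+2\phi$.

(a) Let $t$ be the least counterexample. Then $t\ge1$, $e=k-1$, $|I|=2$ and $\fl M=\fl{tN}=-1$. Suppose first that $U$ is the set of core legs. By \eqref{eq:core} we have $m_i+tb_i<p_i$ for $i\in I$, so $t=1$. The two numbers $J_i$ for $-v$ then sum to $1+\phi(\rho-1)$. Lemma~\ref{lem:J} gives $\xi\cdot v\ge3+\phi(1+2\rho-s)>3+2\phi$, a contradiction.

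So $U$ contains a spare leg $\lambda$, and $tr_\lambda<1$. Put $\Omega=\omega-M-tN\ge0$, and let $S=\sum_Ul_i\bx_i$ be formed from the $U$-residues of $\Omega$. By \eqref{eq:A} and \eqref{eq:unimodal},
\[A(0)+A(\Omega)=\sum_{t'=0}^t\big(\chi(t'N)-\chi(M+t'N)\big)\ge2.\]
Thus $A(E)>1$ for $E=S+\bx_\lambda$ or for $E=\Omega+\bx_\lambda$. We show that $E+M$ is minimal, contradicting \eqref{eq:key}. For $0\le t'<t$ we have $\chi(E+M+t'N)\ge0$ by the choice of $t$. The same holds for $t'\ge t$ by \eqref{eq:core}, since $E$ has residue $p_\lambda-tb_\lambda$ at $\lambda$. For negative times we use $E+M\le\omega+\bx_\lambda-tN$, together with $\chi(\omega+\bx_\lambda-t'N)=-\chi(t'N-\bx_\lambda)\le0$ for $t'\ge1$.

(b) If this fails, then $j\ge1$. We have $\sum_IJ_i=j-\phi(e-k+\rho)$, so Lemma~\ref{lem:J} gives $\xi\cdot v\ge3+\phi(|U|-s)$. Hence $|U|-s\le2$, and by coprimality the multiplicities in $U$ are $2,3,5$. Now $\xi\cdot v\ge3+\frac{59}{30}\phi$. To contradict \eqref{eq:three}, it suffices to find $E$ supported on $U$ with $\deg E\le\frac45$ and $L+E$ minimal.

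If $e\ge k$, take $E=0$. If $e=k-1$ and $U$ contains a spare leg $\lambda$, take $E=(p_\lambda-b_\lambda)\bx_\lambda$. Otherwise $U$ is the set of core legs. If $\rho\ge\frac{37}{30}$, take $E=4\bx_i$ with $p_i=5$. There is no dip at a time $t$ prime to $5$, by \eqref{eq:core}. For $5\mid t$ we have $\chi(L+E+tN)\ge t(\rho-1)-\frac76\ge0$.

There remains the case in which $(r_1,r_2,r_3)=(\frac12,\frac13,\frac15)$ and $I=\{4,5\}$. Write $I=\{i,i'\}$ with $J_i\ge\frac12(1-\frac\phi{30})$. This is positive by Lemma~\ref{lem:phi}, so $H_i\ge2-\frac\phi{30}$. The inequality $\xi\cdot v\le3+2\phi$ reads $H_i+H_{i'}\le3$. Giving $i'$ type 2 yields $H_i+H'_{i'}+2\phi\le3$. Adding these gives $H_i\le2-\phi$, a contradiction.
\end{proof}

We next arrange the characteristic vectors $c\in Z$ in an array. The \emph{column} of $c$ is $t=c\cdot\sigma$, and its \emph{row} is $x=-c\cdot y_0/(2y_0^2)$. The rows form a coset of $\Z$ in $\frac12\Z$. The moves $c\mapsto c+2u$, $c\mapsto c-2x_0$ and $c\mapsto c-2\eta\sigma$ change $(t,x)$ by $(2,0)$, $(0,1)$ and $(2n,wP)$ respectively. Let $F(t,x)$ be the minimum of $h$ at position $(t,x)$, so that $F(-t,-x)=F(t,x)$. The vectors at one position have a common state $L$, whose $U$-residues depend only on the row. We have
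\begin{equation}\label{eq:F}
F(t,x+1)-F(t,x)=\chi(L),\qquad A(L)=F(t-2,x)-F(t,x)-\eta\,\frac{t-1}{2n}.
\end{equation}
By \eqref{eq:unimodal}, the sublevel sets of $F$ in each column are intervals. We will also use the identity
\begin{equation}\label{eq:second}
h(c+2u)+h(c-2u)=2h(c)+1.
\end{equation}

Put $f(x)=\min_tF(t,x)$. Decomposing $c$ along $y_0$, $Z_U$ and $Z_I$ gives
\begin{equation}\label{eq:f}
f(x+1)-f(x)=-\eta\,\frac{x+\frac12}{\alpha P}+\sum_U\Big(\frac{p_i-1}{2p_i}-\frac{l_i}{p_i}\Big)+\theta(x),
\end{equation}
where $\theta$ has period $\alpha$ and mean zero. Let $\cS$ be the set of states $L$ whose $U$-residues vanish and which satisfy $\chi(L)\ge0$ and $\chi(L+M)\ge1$. Put
\[\kappa=|U|-1-s-1/\alpha.\]

\begin{lemma}\label{lem:bump}
Let $i\in U$ and $0\le l<p_i$ with $l/p_i\le\kappa/2$. Then some $L\in\cS$ has $A(L)\le-1-\phi l/p_i$.
\end{lemma}
\begin{proof}
Since $f$ is integer valued, $\theta(x+P)\equiv\theta(x)+\eta/\alpha\bmod1$. So the $\alpha$ values of $\theta$ differ pairwise by at least $1/\alpha$, and the largest is at least $\frac12(1-\frac1\alpha)$. By coprimality there is a class of rows modulo $\alpha P$ on which $\theta$ is largest, $l_i=l$, and the other $U$-residues vanish. On this class the periodic part of \eqref{eq:f} is at least $1+\frac\kappa2-\frac l{p_i}\ge1$. So the class contains a row $x$ with $f(x+1)=f(x)+1$ and $\eta(x+\frac12)\ge0$. As $f$ is even, $x\ne-\frac12$.

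Call a position \emph{low} if $F\le f(x)$ there. In each column the low positions lie on one side of row $x+1$.

\begin{claim}
Row $x$ contains a low position $(t,x)$ with $\eta(t+1)\ge0$ such that $(t+2,x)$ is not low.
\end{claim}
\begin{proof}
Each row has finitely many low positions. Let $t$ be the last low column in row $x$.

Let $\eta=-1$, so that $-x\ge x+2$. The columns containing low positions are consecutive, by \eqref{eq:column}. A column whose low rows exceed $x+1$ cannot be followed by one whose low rows are less than $x+1$. Indeed, that would give a state $L$ with $\chi(L)\ge1$ and $\chi(L+M+dN)<0$ for some $d\ge1$, contrary to Lemma~\ref{lem:floors}(a). Since $(-t,-x)$ is low, we get $t<-t$.

Let $\eta=1$, so that $x\ge0$, and suppose that $t\le-2$. Then $(-t,-x)$ is low, and by \eqref{eq:column} every later column contains a low position. Far enough out, these positions lie in rows beyond $x+1$. So there is $t'\ge2$ such that the low rows of column $t'$ are at most $x-1$, while those of column $t'+2$ are at least $x+2$. If $c$ minimizes $h$ in column $t'$, then $h(c-2u)\ge h(c)$ by \eqref{eq:column}. So $h(c+2u)\le f(x)+1$ by \eqref{eq:second}. Hence $F(t'+2,\cdot)$ equals $f(x)+1$ on the rows $x-1$, $x$ and $x+1$. But two legs of $U$ tick at row $x$, so the second difference there is at least $e-k+2>0$. This is a contradiction.
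\end{proof}

By \eqref{eq:second} we have $F(t+2,x)=f(x)+1$. Let $L'$ be the state at $(t+2,x)$. By \eqref{eq:F}, it satisfies $\chi(L')\ge0$, $\chi(L'+M)\ge1$ and $A(L')\le-1$. Take $L=L'-l\bx_i$.
\end{proof}

\begin{lemma}\label{lem:235}
We have $\kappa\ge0$.
\end{lemma}
\begin{proof}
Otherwise $\alpha=1$ and the multiplicities in $U$ are $2,3,5$, so $|I|=2$. Then $Z_I$ is unimodular, and its orthogonal complement is spanned by $Z_U$ and $x_0-\pi$. By \eqref{eq:rho}, either $\eta=-1$ and $\rho=\frac{31}{30}$, or $\eta=1$ and $\rho=\frac{59}{30}$. In the first case the complement is $E_8$, whereas $Z$ is diagonal.

In the second case the legs in $U$ are single vertices of weights $2,3,5$, and $(x_0-\pi)^2=1$. The rows are integers, and \eqref{eq:f} gives
\[f(0)-1=f(1)=\dots=f(6),\qquad f(x)\le f(1)\ \text{ for }x\ne0.\]
In row $0$ the three legs contribute $2+3+5$ to the norm. So $f(0)=1+d_0/2$, where $4d_0+\rk Z_I$ is the least norm of a characteristic vector of $Z_I$.

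Put $F'(t,x)=F(t,x)-f(x)$ and $D(t)=\min_xF'(t,x)\ge0$. The function $F'$ depends only on the components in $Z_I$, so $F'(t+2w,x+1)=F'(t,x)$. Its second differences in $x$ are at least $e-k+2\ge1$. Choose $t$ with $D(t)$ largest, and with the minimum of $F'(t,\cdot)$ attained in row $2$. The minimum in column $t+4w$ is then attained in row $4$. By the values of $f$ and \eqref{eq:unimodal}, the minimum of $F$ in both columns is $f(1)+D(t)$. By \eqref{eq:column}, we have $F\ge f(1)+D(t)$ on all columns in $[t,t+4w]$. Two of these columns, at distance $2w$, have $D=0$, and in one of them $F'$ vanishes in a non-zero row. So $D$ is identically zero.

The vector $\pi$ and the two legs in $I$ span a linear lattice $\Lambda'$ of index $w$ in $Z_I$. Let $Y'$ be the corresponding lens space. Since $D=0$, its $d$-invariant equals $d_0$ on every $\mathrm{spin}^c$ structure represented by a characteristic vector of $Z_I$. These are exactly the structures $\mathfrak s$ for which $d$ is constant modulo $2$ on the orbit of $\mathfrak s$ under the metabolizer $Z_I/\Lambda'$. The same metabolizer defines a unimodular overlattice of the positive definite plumbing lattice of $-Y'$. By this description, its characteristic vectors represent the same structures. Elkies' theorem \cite{Elk}, applied to this overlattice, gives $-d_0\le0$.

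Thus $f(0)\ge1$. By \eqref{eq:column}, every column contains a position with $F\le0$. These positions lie in negative rows for $t\ll0$ and in positive rows for $t\gg0$. Two adjacent columns where they change sides give a state $L$ with $\chi(L)\ge1$ and $\chi(L-M+dN)<0$ for some $d\ge1$. Hence $\fl{dN-M}\le-2$. But $\sum_U\fl{dr_i}\ge d-1$ implies that $\fl{dN-M}\ge\fl{N-M}$. This contradicts Lemma~\ref{lem:floors}(b).
\end{proof}

\section{The bound on the number of exceptional fibers}\label{sec:proof}
Choose $T\in\cS$ minimizing $A$, and write $A(T)=-1-\phi B$. By Lemmas~\ref{lem:bump} and \ref{lem:235} we have $B\ge0$. By \eqref{eq:key} and Lemma~\ref{lem:safe}, it follows that $\chi(T)=0$, $B<1$ and $e=k-1$, and that $T$ has a dip. Let $d$ be its first dip. By \eqref{eq:unimodal}, we have $\chi(T+tN)=0$ for $0\le t<d$. So exactly one leg ticks at each time $1,\dots,d-1$, and no leg ticks at time $d$. For $i\in U$ put
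\[e_i=1-\{dr_i\}\in(0,1),\]
where the braces denote the fractional part.

If $|I|=2$, then Lemma~\ref{lem:floors}(b) shows that no state in $\cS$ has a dip at time $1$. So for $T$, some leg in $I$ ticks at time $1$, and this leg is core by Lemma~\ref{lem:safe}(a). Hence $U$ contains a spare leg, whatever the size of $I$. By \eqref{eq:core}, a dip $t$ of any state in $\cS$ satisfies $tr_\lambda<1$ for all spare legs $\lambda$.

Let $S_t=\sum_Ul_i\bx_i$ be formed from the $U$-residues of $\omega-tN$. Suppose that $t$ is the $m$th dip of a state $L\in\cS$. Put
\[\iota=\chi(L+M+tN)\ge0,\qquad L^*=\omega-tN-L-M-S_t+\iota\bc.\]
Then $L^*\in\cS$. By \eqref{eq:A} and \eqref{eq:unimodal} we have $A(L+(t+1)N)-A(L)\ge1+m+\iota$, and therefore
\begin{equation}\label{eq:dual}
A(L)+A(L^*)\le-1-m-\iota(1-\phi)-\phi\deg S_t.
\end{equation}
If $\phi>1$, then $\iota=0$ by Lemma~\ref{lem:phi}. So in all cases the $m$th dip $t$ of $T$ satisfies
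\begin{equation}\label{eq:dips}
2B\ge(m-1)/\phi+\deg S_t.
\end{equation}

\begin{prop}\label{prop:deficits}
For each $i\in U$ we have $e_i>B$ and $e_i>\kappa/2$. Moreover,
\begin{equation}\label{eq:star}
\sum_Ue_i-2\min_Ue_i<s.
\end{equation}
\end{prop}
\begin{proof}
It suffices to prove that $e_i>B$. The second inequality then follows from Lemma~\ref{lem:bump} with $l=p_ie_i$. The third follows from \eqref{eq:dips}, since $\deg S_d=\sum e_i-s$.

Let $E=\sum_Ul_i\bx_i$ have non-negative coefficients and $\deg E\le B$. Suppose that $l_i=0$ on a spare leg in $U$, or on two core legs in $U$. Then $T+E$ is not minimal, so it has a dip $t$ by Lemma~\ref{lem:safe}(b). This means that $t$ is a dip of $T$ and $E\le S_t$. If some $l_i\ge p_ie_i$, then $t\neq d$.

If $i$ is spare, then $p_ie_i=p_i-db_i$, and $T+p_ie_i\bx_i$ has no dip by \eqref{eq:core}. So $e_i>B$.

Now suppose that $i$ is core and $e_i\le B$. Let $\lambda\in U$ be spare, and let $i'\in U\setminus\{\lambda\}$. Form $E$ from $p_ie_i\bx_i$ by adding the largest multiple of $\bx_{i'}$ which keeps $\deg E\le B$. The resulting dip of $T$ is not the first, so \eqref{eq:dips} gives
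\begin{equation}\label{eq:fill}
B>1/\phi-1/p_{i'}.
\end{equation}

Suppose that $U$ contains two spare legs. Take them to be $\lambda$ and $i'$, with $p_\lambda<p_{i'}$. Since $B<e_\lambda\le1-d/p_\lambda$, we obtain
\[1-1/\phi>d/p_\lambda-1/p_{i'}\ge d/P.\]
So $\phi>1$, and Lemma~\ref{lem:phi} gives $Q>d$. Thus $M=\bx_a$ for a leg $a$ with $p_a=Q$. But adding $M$ increases $\chi$ both at $T$ and at $T+dN$, so $p_a$ divides $d$. This is a contradiction.

Otherwise $\phi\le1$ by Lemma~\ref{lem:phi}, and $U$ contains two core legs $a,a'$. By \eqref{eq:fill} we may take $E$ to be $(p_a-1)\bx_a$ or $(p_{a'}-1)\bx_{a'}$. Each choice gives a dip of $T$ other than $d$. If these dips coincide, then $\deg S_t>1$ at that dip. If they do not, then $T$ has three dips. Either way \eqref{eq:dips} gives $B\ge1$, a contradiction.
\end{proof}

One case is not excluded by these inequalities alone. We treat it using the two legs in $I$.

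\begin{lemma}\label{lem:alpha1}
We cannot have both $|U|=3$ and $\alpha=1$.
\end{lemma}
\begin{proof}
Suppose that we do. Then $|I|=2$, and $s<1$ by Lemma~\ref{lem:235} and coprimality. Let $\lambda\in U$ be spare. Let $L\in\cS$ have a dip, and let $\nu(t)\ge1$ be the number of ticks of the legs in $I$ at times $1,\dots,t$. Then
\[\chi(L+tN)=\nu(t)-t+\sum_U\fl{tr_i}.\]
For $t<p_\lambda$, equation \eqref{eq:rho} gives $\sum_U\fl{tr_i}\ge t\rho-3+s>\beta t-3$, where $\beta\ge1$. So $\beta=1$, and the first dip of $L$ is the first $t$ with $\sum_U\fl{tr_i}=t-2$. In particular it equals $d$, and $\nu(d)=1$. Note that $2\le d<p_\lambda\le P/6$.

Write $p,b,r,m$ and $p',b',r',m'$ for the data of the two legs in $I$, with $r\ge r'$. By \eqref{eq:rational} we have $\fl{dr}\ge1$. Hence $\fl{dr}=1$ and $dr'<1$, and the unprimed leg ticks at time $1$. Put $\gamma=\eta/(\eps P)$. From \eqref{eq:bessel} and \eqref{eq:rho} we get
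\[\eps=r+r'-\eta/P,\qquad w^2=pp'(r+r'),\qquad w\phi=1+\gamma.\]
Thus $|\gamma|<\frac15$. By \eqref{eq:bessel} we cannot have $p=p'=2$, so $w\ge3$ and $\phi<\frac25$. We also have $\sum_Ue_i=1+\eta d/P$, and so
\[2B-\deg S_d<s-\tfrac13(1+\eta d/P)<\tfrac34.\]
The vector $x_0-\pi\in Z$ is orthogonal to the legs in $I$, which gives $wm_i\equiv b_i\bmod p_i$ for $i\in I$. By \eqref{eq:a}, the differences between values of $a_i$ lie in $\frac1{p_i}\Z$, and $wa_i(l)+l/p_i$ is constant modulo $1$.

\begin{claim}
The only state in $\cS$ with a dip is $T=\omega-dN-S_d=-M$.
\end{claim}
\begin{proof}
Let $L\in\cS$ have a dip. By \eqref{eq:dual} and the estimates above, $\iota=0$ and
\[0\le A(L)-A(T)<\tfrac34\phi<\tfrac9{10w}.\]
For $i\in I$ we have $A(L+\bx_i)-A(L)=(1+wz+\gamma)/(wp_i)$, where $z$ is an integer and $p_i$ divides $1+wz$. As $w\ge3$, the integer $1+wz$ is non-zero. So the difference has absolute value at least $\frac9{10w}$, and $L+\bx_i\in\cS$ has no dip. It follows that the $I$-residues of $\omega-dN-L$ vanish, that is, $L=\omega-dN-S_d$. Since $\iota=0$, the state $L^*=-M$ also has a dip at $d$. So it equals $L$.
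\end{proof}

The residues of $T$ on the two legs are therefore $p-m$ and $p'-m'$, where $m=db-p+1$ and $m'=db'+1$. They are non-zero by \eqref{eq:bessel}. The tick at time $1$ gives $m\le b$, and hence $(d-1)r<1$. Put $\mu=m/p$ and $\mu'=1-m'/p'$. Then $\mu-\mu'=\deg M>0$.

\begin{claim}
Suppose that $r+r'\ge\frac2{d+1}$. If $i\in I$ and $p_i-m_i<l<p_i$, then $a_i(l)\ge a_i(p_i-m_i)$.
\end{claim}
\begin{proof}
Raise the $i$th residue of $T$ to $l$. This increases the degree by some $\delta\in(0,1)$. The new state $L\in\cS$ has no dip, so it is minimal and $A(L)-A(T)>\phi B$. Suppose that $a_i$ changes by $\delta'<0$. The integer $w\delta'+\delta$ is then at most zero, so
\[\phi B<\delta'+\phi\delta\le\gamma\delta/w.\]
Hence $\eta=1$ and
\[B<\frac\gamma{1+\gamma}=\frac1{(r+r')P}\le\frac{d+1}{2P}.\]
On the other hand, $2B\ge\deg S_d=1-s+d/P\ge(d+1)/P$.
\end{proof}

We deduce that $\mu'\ge r'$. Otherwise $p'-m'<b'$, so $r'\ge\frac1{d+1}$, and by \eqref{eq:a} the residue $l=2p'-m'-b'$ contradicts the claim.

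We also deduce that $\mu\le\frac12$. For $d\ge3$ this follows from $\mu\le r<\frac1{d-1}$. If $d=2$ and $\mu>\frac12$, then $r\ge\frac23$. Two applications of \eqref{eq:a} give $a_i(p-1)-a_i(p-m)=1-2\mu<0$, which again contradicts the claim.

For the primed leg, both $\mu'$ and $1-\mu'=dr'+1/p'$ are at least $r'$. So the projection of $v$ to this leg has norm at least $1-r'$, by Lemma~\ref{lem:norm}(c). By Lemma~\ref{lem:norm}(b), the projection to the other leg has norm at least $\mu>\mu'\ge r'$. This contradicts \eqref{eq:bessel}.
\end{proof}

\mainthm*
\begin{proof}
Suppose that $k\ge5$. The surgery is integral \cite{BZ94,BZ98}, and after mirroring we may assume that it is positive. So all of the above applies. Recall that $\alpha$ and the multiplicities in $U$ are pairwise coprime, and that $e_i$ is a multiple of $1/p_i$ with $\kappa/2<e_i<1$. In particular $|e_i-e_{i'}|\ge1/(p_ip_{i'})$ for $i\ne i'$. We will twice use that coprime integers $p',p''\ge5$ satisfy
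\begin{equation}\label{eq:small}
\frac1{p'}+\frac1{p''}-\frac1{p'p''}\le\frac13.
\end{equation}

If $|U|\ge5$, then $s\le\frac{247}{210}+\frac{|U|-4}{11}<\frac{|U|-2}2$. So $\kappa>1$ and every $e_i$ exceeds $\frac12$, contradicting \eqref{eq:star}.

If $|U|=4$, then \eqref{eq:star} gives $s>2\min e_i>\kappa\ge2-s$. So $s>1$, and the multiplicities are $2,3,p',p''$. As $\kappa>\frac23$, the first two values of $e_i$ are $\frac12$ and $\frac23$. Now \eqref{eq:star} gives $\frac76+\frac1{p'p''}<\frac56+\frac1{p'}+\frac1{p''}$, contradicting \eqref{eq:small}.

Thus $|U|=3$, so $d\ge2$, and $\alpha\ge2$ by Lemma~\ref{lem:alpha1}. Let the multiplicities be $p<p'<p''$, with corresponding values $\epsilon,\epsilon',\epsilon''$ of $e_i$. By \eqref{eq:star} we have $\epsilon+|\epsilon'-\epsilon''|<s$, and the same holds after permuting the three values.

\emph{Case $p\ge4$.} If $\alpha=2$, then $s<\frac12$, and otherwise $s<\frac23$. So $\kappa>1$ and $\epsilon>\frac12$. For $p=4$ or $5$ we get $\epsilon\ge\frac35>s$. For $p\ge6$ we get $\epsilon>\frac12>s$. Both are contradictions.

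\emph{Case $p=3$.} Here $\kappa\ge\frac32-\frac{47}{60}>\frac23$, so $\epsilon=\frac23$. By \eqref{eq:small} we must have $p'=4$. Then $1/p''+1/\alpha\le\frac15+\frac17$, so $\kappa>1$ and $\epsilon'=\frac34$. This gives $\frac34+\frac1{3p''}<\frac7{12}+\frac1{p''}$, which is false.

\emph{Case $p=2$.} Here $\epsilon=\frac12$, so $d\ge3$ is odd and $\kappa<1$. Thus $1/p'+1/p''+1/\alpha>\frac12$, which forces $p'=3$ or $\alpha=3$. Recall that for $T$, at most one leg ticks at each time $1,\dots,d$.

If $p'=3$, then $\kappa>\frac23$, so $\epsilon'=\frac23$. This leg does not tick at time $d$, so it has $r_i=\frac13$, and $d\equiv1\bmod6$. Hence $d\ge7$. But two legs tick at time $6$.

If $\alpha=3$, then $1/p'+1/p''>\frac16$. The leg of multiplicity two ticks at time $2$, so the other two legs have $r',r''<\frac12$. By \eqref{eq:rho}, $r'+r''=\frac\beta3-\frac12-\frac\eta{3P}$, where $\beta=2$ or $\beta\ge4$. If $\beta\ge4$, then $r',r''>\frac13$, and both legs tick at time $3$. So $\beta=2$. This forces $\eta=-1$, $r'=1/p'$ and $r''=1/p''$, with $p'\ge7$. Then $Z$ is diagonal and $Z_U=A_1\oplus A_{p'-1}\oplus A_{p''-1}$. These root lattices embed in the standard way on disjoint sets of coordinates, so $Z_U^\perp$ is the orthogonal sum of $\langle2\rangle$, $\langle p'\rangle$, $\langle p''\rangle$ and copies of $\langle1\rangle$. By the Cauchy--Binet formula, its corank one sublattice $Z_I$ has determinant at least $2p'$. This contradicts $\alpha=3$ and completes the proof.
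\end{proof}

\end{document}
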